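\documentclass[12pt]{article}
\usepackage{amsthm}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Af}{\mathbb{A}_{\mathrm{f}}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\nr}{\operatorname{nr}}

\begin{document}

\title{The growth of isomorphic subgroups in nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\Gamma$ be the torsion-free nilpotent group of class two and Hirsch length $7$ with presentation
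\[
\Gamma=\left\langle
\begin{array}{c}
x_1,x_2,x_3,x_4,y_1,y_2,y_3:\ [x_1,x_2]=[x_3,x_4]=y_1,\ [x_1,x_3]=y_2,\\
{}[x_1,x_4]=[x_2,x_3]=y_3,\ [x_2,x_4]=y_2^{-3}y_3,\ y_1,y_2,y_3\text{ central}
\end{array}
\right\rangle .
\]
Many of its subgroups have the same profinite completion as $\Gamma$, but only some of these are isomorphic to $\Gamma$. For any finitely generated torsion-free nilpotent group $G$, the two kinds of subgroup are counted by the series
\[
\zeta_G^{\wedge}(s)=\sum_{\widehat H\cong\widehat G}|G:H|^{-s},\qquad
\zeta_G^{\cong}(s)=\sum_{H\cong G}|G:H|^{-s},
\]
where $H$ runs over subgroups of finite index. For $\Gamma$ the gap between them is measured by an elliptic curve.

\begin{theorem}\label{example}
Let $E$ be the elliptic curve $y^2+y=x^3-x^2$, of conductor $11$. Put $w=5s-12$,
\[
\xi(w)=\zeta(w)\zeta(w-1)(1-11^{1-w}),\qquad \rho(w)=\zeta(2w)(1+11^{-w}).
\]
Then
\[
\zeta_\Gamma^{\wedge}(s)=\frac{\xi(w)^2}{\rho(w)},\qquad
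\zeta_\Gamma^{\cong}(s)=\frac{\bigl(3\xi(w)+2L(E,w)\bigr)^2}{25\,\rho(w)}.
\]
\end{theorem}

In general $\zeta_G^{\cong}(s)$ has no Euler product, so it lies outside the existing analytic theory of zeta functions of groups. Our main result is an analytic continuation and an asymptotic formula for every $G$. They apply equally to any other isomorphism type of subgroup of finite index. We leave aside the groups with no proper subgroup isomorphic to themselves, for which $\zeta_G^{\cong}(s)=1$.

\begin{theorem}\label{main}
Let $G$ be a finitely generated torsion-free nilpotent group which is isomorphic to a proper subgroup of itself. There are a rational number $\alpha>0$ and an integer $b\geq1$, depending only on the rational Lie algebra of $G$, with the following properties. Let $G_0$ be any subgroup of finite index in $G$, and put
\[
\zeta_{G,G_0}(s)=\sum_{H\leq G,\ H\cong G_0}|G:H|^{-s}.
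\]
\begin{enumerate}
\item This series has abscissa of convergence $\alpha$. It continues meromorphically to $\re s>\alpha-\delta$ for some $\delta>0$, and its only pole there is at $s=\alpha$, of order exactly $b$.
\item There are $\delta'>0$ and a real polynomial $P$ of degree $b-1$, with positive leading coefficient, such that the number of subgroups $H\cong G_0$ of index at most $n$ in $G$ is
\[
n^{\alpha}P(\log n)+O(n^{\alpha-\delta'}).
\]
\end{enumerate}
\end{theorem}

Formulae for $\alpha$ and $b$ are given in Section 5.

\begin{corollary}\label{proportion}
Let $G$ be as in Theorem \ref{main}. Among the subgroups $H$ of index at most $n$ with $\widehat H\cong\widehat G$, the proportion with $H\cong G$ tends to a positive limit as $n\to\infty$.
\end{corollary}

\begin{proof}
These subgroups fall into finitely many isomorphism classes, by Pickel's theorem \cite{Pickel}. Apply Theorem \ref{main} to each class.
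\end{proof}

\begin{corollary}
For a prime $p\neq11$, the number of subgroups of index $p^5$ in $\Gamma$ which are isomorphic to $\Gamma$ is
\[
2p^{12}\Bigl(p+1-\tfrac25|E(\F_p)|\Bigr),
\]
where $E(\F_p)$ includes the point at infinity. No finite set of rational functions of $p$ accounts for all these values.
\end{corollary}

\begin{proof}
The formula is read off from Theorem \ref{example}. If finitely many rational functions sufficed, then Hasse's inequality would force $p+1-|E(\F_p)|$ to be bounded. But $E$ has no complex multiplication, so by \cite{Serre} this integer takes every value modulo every sufficiently large prime.
\end{proof}

\begin{corollary}\label{limits}
The limit in Corollary \ref{proportion} is $9/25$ for $\Gamma$, and for $\Gamma\times\Z$ it is
\[
\left(\frac35+\frac{2L(E,10)}{5\,\xi(10)}\right)^2.
\]
\end{corollary}

We prove Theorem \ref{main} in Sections 3 to 6, and Theorem \ref{example} and Corollary \ref{limits} in Section 7.

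\section{Background}

Grunewald, Segal and Smith \cite{GSS} attached four Dirichlet series to a finitely generated torsion-free nilpotent group. Two of them count all subgroups and all normal subgroups of finite index, and the other two are $\zeta_G^\wedge$ and $\zeta_G^\cong$. They showed that the first three are Euler products of rational functions in $p^{-s}$.

For the first two series, du Sautoy and Grunewald \cite{dSG} proved that the abscissa of convergence $\alpha$ is rational, that there is a meromorphic continuation past it, and that the counting function is asymptotic to $cn^\alpha(\log n)^{b-1}$. The local factors of $\zeta_G^\wedge$ are integrals over an algebraic group, and were studied in this form by du Sautoy and Lubotzky \cite{dSL}. They also come under the model-theoretic methods of Hrushovski, Martin and Rideau \cite{HMR}.

All of this work proceeds one prime at a time. That is possible because each of the three families is defined by conditions on the pro-$p$ completions of a subgroup. Being isomorphic to $G$ is not such a condition, and the fourth series has been left behind. As far as we know, the following question has not been answered before.

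\medskip
\noindent\textbf{Question} \textsl{Do the conclusions of the theorem of du Sautoy and Grunewald hold for $\zeta_G^\cong(s)$?}
\medskip

Theorem \ref{main} says that they do. We write $\zeta_G^\cong$ as a finite sum indexed by automorphic forms on the automorphism group, in which each term is an Euler product away from finitely many primes. We then compare each of these products with a product of Hecke $L$-functions.

The tools come from the study of rational points of bounded height. The local calculation is that of Denef \cite{Denef}, in the geometric form used by Chambert-Loir and Tschinkel \cite{CLT}. The separation of characters from the rest of the automorphic spectrum is modelled on the work of Shalika, Takloo-Bighash and Tschinkel \cite{STT} and of Gorodnik, Maucourant and Oh \cite{GMO} on semisimple groups. Our groups need be neither reductive nor connected, and cusp forms can contribute to the leading term, as the group $\Gamma\times\Z$ shows.

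The first nilpotent group whose subgroup counts involve an elliptic curve is due to du Sautoy \cite{duS}. There the curve is cut out by a determinant of commutators. In $\Gamma$ it enters instead through the theta series of a quaternion order, and the ideal theory which we use for this is classical (see \cite{Voight}).

\section{Subgroups and automorphisms}

Fix $G$ and $G_0$ as in Theorem \ref{main}. Let $\fL$ be their rational Lie algebra, so that both lie in the Malcev completion $\exp\fL$. Let $\bA$ be the algebraic group $\operatorname{Aut}(\fL)$, and let $\bC$ be its identity component. We choose a basis of $\fL$, and integral models of all the groups and varieties which occur. ``Almost all $p$'' means all but finitely many primes. We write $\A$ and $\Af$ for the adeles and the finite adeles of $\Q$.

The pro-$p$ completions $\widehat G_p$ and $\widehat G_{0,p}$ are compact open subgroups of $\exp(\fL\otimes\Q_p)$. Put
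\[
K_p=\{g\in\bA(\Q_p):g\widehat G_{0,p}=\widehat G_{0,p}\},\qquad
M_p=\{g\in\bA(\Q_p):g\widehat G_{0,p}\leq\widehat G_p\}.
\]
Each $M_p$ is a bounded set of matrices. Let $K=\prod_pK_p$ and $M=\bA(\Af)\cap\prod_pM_p$. For $g\in M$ let $H_g$ be the subgroup of finite index in $G$ whose pro-$p$ completions are the groups $g_p\widehat G_{0,p}$. The following description is the one underlying \cite{GSS} and \cite{Pickel}.

\begin{lemma}\label{dictionary}
The map $gK\mapsto H_g$ is a bijection from $M/K$ to the set of subgroups of finite index in $G$ with the same profinite completion as $G_0$. We have
\[
|G:H_g|=|G:G_0|\prod_p|\det g_p|_p^{-1},
\]
and $H_g\cong G_0$ if and only if $g\in\bA(\Q)K$.
\end{lemma}

\begin{proof}
Subgroups of finite index in $G$ correspond to open subgroups of $\prod_p\widehat G_p$. An isomorphism between compact open subgroups of $\exp(\fL\otimes\Q_p)$ extends uniquely to an element $g_p$ of $\bA(\Q_p)$, which multiplies Haar measure by $|\det g_p|_p$. This gives the bijection and the index. Likewise $H_g\cong G_0$ if and only if $H_g=\gamma G_0$ for some $\gamma\in\bA(\Q)$, and this equality holds if and only if $gK=\gamma K$.
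\end{proof}

Let $\bN$ be the unipotent radical of $\bC$. There is a central extension $\bH\to\bC/\bN$ whose kernel is a product of tori $\operatorname{Res}_{F/\Q}\mathbb{G}_m$, with $\bH$ connected reductive and with simply connected derived group \cite{Kottwitz}. Write this derived group as $\bS_1\times\dots\times\bS_k$, with each $\bS_i$ almost simple over $\Q$. By the Levi decomposition and Hilbert's Theorem 90, both $\bC$ and $\bH$ map onto $\bC/\bN$ on points over $\Q$, $\Q_p$ and $\Af$.

We fix a finite set $S$ of primes such that the following hold for $p\notin S$:
\begin{enumerate}
\item $K_p=\bA(\Z_p)$, and $M_p$ is the set of integral matrices in $\bA(\Q_p)$;
\item $\bA(\Q_p)=\bC(\Q_p)K_p$;
\item $\bH$ and $\bC/\bN$ are reductive over $\Z_p$, and both $\bC(\Z_p)$ and $\bH(\Z_p)$ map onto $(\bC/\bN)(\Z_p)$.
\end{enumerate}
The first holds for almost all $p$ because $\log\widehat G_p$ and $\log\widehat G_{0,p}$ are then the $\Z_p$-span of our basis. The others hold for almost all $p$ by Lang's theorem and Hensel's lemma.

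A subscript $S$ will denote a product over the primes in $S$. Let $z_1,\dots,z_t$ represent the cosets $\bC(\Q_S)\backslash\bA(\Q_S)$. Choose a compact open subgroup $U=\prod_pU_p$ of $\bC(\Af)$ which lies in every $z_iKz_i^{-1}$, with $U_p=\bC(\Z_p)$ for $p\notin S$. Let $V$ be the space of complex functions on
\[
\bC(\Q)\backslash\bC(\Af)/U.
\]
This set is finite, by Borel's theorem on class numbers \cite{Borel}.

\section{Hecke operators}

Consider any function on $\bC(\Af)$ which is left invariant under $\bC(\Q)$ and right invariant under an open subgroup. It is invariant under $\bN(\Af)$, because $\bN(\Q)$ is dense in that group. So we may regard it as a function on $\bH(\Q)\backslash\bH(\A)$ which does not depend on the real component. Modulo the connected real points of the split centre, this quotient has an invariant probability measure \cite{Borel}. Integration against it will be called the \emph{mean}. The mean is unchanged by the right translations $R(g)f(x)=f(xg)$, and it is positive on any of our functions which is non-negative and not zero. It gives an inner product on $V$.

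For $p\notin S$ and $g\in\bC(\Q_p)$, define an operator on $V$ by
\[
T_gf(x)=\int_{U_p}f(xug)\,du,
\]
where $U_p$ has measure $1$. These are spherical Hecke operators of the reductive group $\bC/\bN$, so they commute \cite{Cartier}. The adjoint of $T_g$ is $T_{g^{-1}}$, and hence they are simultaneously diagonalizable.

We also have commuting projections on $V$,
\[
P_if(x)=\int_{\bS_i(\Q)\backslash\bS_i(\A)}f(yx)\,dy\qquad(1\leq i\leq k),
\]
where $dy$ is the invariant probability measure. They commute with right translations. So $V=\bigoplus_JV_J$, where $J\subseteq\{1,\dots,k\}$ and $V_J$ is the subspace on which $P_i=0$ for $i\in J$ and $P_i=1$ for $i\notin J$.

Put $\bH_J=\bH/\prod_{i\notin J}\bS_i$, and let $\bT_J$ be its connected centre. We use two facts about torsors under a simply connected semisimple group \cite[Chapter 6]{PR}: over $\Q_p$ they always have a point, and over $\Q$ they have a rational point if they have a real one. The first fact, with Lang's theorem, shows that $\bH(\Af)$ maps onto $\bH_J(\Af)$. Thus the members of $V_J$ are functions on $\bH_J(\Af)$. The central subgroup $\bT_J(\Af)$ acts on $V_J$ by translation and commutes with the $T_g$. It acts through a finite group, since it permutes a finite set of double cosets.

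We can therefore choose a basis $\mathcal{B}$ of $V$ such that each $f\in\mathcal{B}$ lies in some $V_J$ and satisfies
\[
T_gf=\theta_f(g)f,\qquad R(z)f=\psi_f(z)f\quad(z\in\bT_J(\Af)).
\]
Here $|\theta_f(g)|\leq1$, and $\psi_f$ is a continuous character of finite order. An element of $\bT_J(\Q)$ in the identity component $\bT_J(\R)^\circ$ lifts to $\bH(\R)$, and so to $\bH(\Q)$ by the second fact. Hence
\begin{equation}\label{positive}
\psi_f=1\text{ on }\bT_J(\Q)\cap\bT_J(\R)^\circ.
\end{equation}

For $p\notin S$ put
\[
I_p(s,f)=\int_{M_p\cap\bC(\Q_p)}\theta_f(g)\,|\det g|_p^s\,dg,
\]
where $dg$ is the left Haar measure giving $U_p$ measure $1$.

\begin{lemma}\label{expansion}
For $\re s$ sufficiently large,
\[
\zeta_{G,G_0}(s)=|G:G_0|^{-s}\sum_{f\in\mathcal{B}}A_f(s)\prod_{p\notin S}I_p(s,f),
\]
where $A_f(s)=\sum_{g\in M_S/K_S}e_f(g)|\det g|_S^s$ for some bounded function $e_f$.
\end{lemma}

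\begin{proof}
Let $\Phi$ be the characteristic function of $\bA(\Q)K$. The function $x\mapsto\Phi(xz_i)$ on $\bC(\Af)$ belongs to $V$, so it equals $\sum_fc_{i,f}f$ for some constants $c_{i,f}$.

Choose a representative $hz_i$, with $h\in\bC(\Q_S)$, for each coset in $M_S/K_S$. For $p\notin S$, each coset in $M_p/K_p$ meets $\bC(\Q_p)$ in exactly one coset of $U_p$. So Lemma \ref{dictionary} gives
\[
|G:G_0|^{s}\zeta_{G,G_0}(s)=\sum_{hz_i}|\det hz_i|_S^s\sum_fc_{i,f}\int f(hy)\prod_{p\notin S}|\det y_p|_p^s\,dy,
\]
where $y$ runs over the restricted product of the sets $M_p\cap\bC(\Q_p)$ with $p\notin S$. This converges absolutely for large $\re s$, since $G$ has polynomial subgroup growth. Replace $y_p$ by $uy_p$ and average over $u\in U_p$. The integral becomes $f(h)\prod_pI_p(s,f)$, and we take $e_f(hz_i)=c_{i,f}f(h)$.
\end{proof}

To estimate $\theta_f$ we need the following case of the bound on automorphic matrix coefficients in \cite{GMO}, which rests on Clozel's proof of property $(\tau)$ \cite{Clozel}.

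\begin{theorem}[\cite{GMO}]\label{tau}
Let $\bS$ be a simply connected group which is almost simple over $\Q$, and let $W$ be a compact open subgroup of $\bS(\Af)$. There are $c,\eta_0>0$ such that
\[
|\langle R(h)\phi,\phi\rangle|\leq c\,p^{-\eta_0}\|\phi\|^2
\]
for almost all $p$, all $h\in\bS(\Q_p)\setminus\bS(\Z_p)$, and all $\phi\in L^2(\bS(\Q)\backslash\bS(\A))$ which have integral zero and are fixed by $\bS(\R)W$.
\end{theorem}

The adjoint group of $\bC/\bN$ is $\prod_i\bS_i^{\mathrm{ad}}$, so an element of $\bC$ has an image in each $\bS_i^{\mathrm{ad}}$.

\begin{lemma}\label{gap}
There is $\eta>0$ with the following property. Let $f\in\mathcal{B}\cap V_J$ and $i\in J$. For almost all $p$, if the image of $g\in\bC(\Q_p)$ does not lie in $\bS_i^{\mathrm{ad}}(\Z_p)$, then $\theta_f(g)=O(p^{-\eta})$, uniformly in $p$ and $g$.
\end{lemma}

\begin{proof}
Write $\bS=\bS_i$ and $X=\bS(\Z_p)$. First let $h\in\bS(\Q_p)\setminus X$. For $x\in\bH(\Af)$, the function $f_x(y)=f(yx)$ on $\bS(\Q)\backslash\bS(\A)$ has integral zero. The projection $P_i$ preserves the mean, by uniqueness of the invariant measure. So $\langle R(h)f,f\rangle$ is the mean of the function
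\[
x\mapsto\langle R(xhx^{-1})f_x,f_x\rangle.
\]
This function is left invariant under $\bH(\Q)$. As the class number is finite, it is enough to bound it for $x$ in a fixed compact subset of $\bH(\Af)$. For such $x$ the $f_x$ are uniformly bounded and have a common level $W$. Moreover $x_p\in\bH(\Z_p)$ for almost all $p$, so that $xhx^{-1}\notin X$. Theorem \ref{tau} now gives
\begin{equation}\label{decay}
\langle R(h)f,f\rangle=O(p^{-\eta_0}).
\end{equation}

Replace $g$ by an element of $\bH(\Q_p)$ with the same image in $\bC/\bN$. The function $T_gf$ is the orthogonal projection of $R(g)f$ onto the vectors fixed by $\bH(\Z_p)$. Its length is at most that of the projection onto the vectors fixed by $X$. Hence
\[
|\theta_f(g)|^2\|f\|^2\leq\int_X\langle R(g^{-1}ug)f,f\rangle\,du.
\]
By the Cartan decomposition \cite{Cartier}, the image of $g$ in $\bS^{\mathrm{ad}}(\Q_p)$ is $u_1\lambda(p)u_2$, with $u_1,u_2$ integral and $\lambda$ a non-trivial cocharacter. So $X\cap gXg^{-1}$ reduces modulo $p$ into a proper parabolic subgroup, and has index greater than $p$ in $X$. For $u$ outside this subgroup we can apply (\ref{decay}). The integral is therefore $O(p^{-1}+p^{-\eta_0})$.
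\end{proof}

\section{The boundary of the automorphism group}

Let $\overline{\bC}$ be the Zariski closure of $\bC$ in the affine space $\operatorname{End}(\fL)$. Then $\bC$ is the part of $\overline{\bC}$ on which $\det\neq0$. The boundary is not empty. For if $\gamma\in\bA(\Q)$ maps $G$ onto a subgroup of index divisible by $p$, then the powers of $\gamma$ which lie in $\bC$ are $p$-adically bounded, and their determinants tend to $0$.

By Hironaka's theorem there is a proper morphism $Y\to\overline{\bC}$ over $\Q$, an isomorphism over $\bC$, such that $Y$ is smooth and
\[
Y\setminus\bC=D_1\cup\dots\cup D_r,
\]
where the $D_j$ are smooth divisors, irreducible over $\Q$, with normal crossings. Let $F_j$ be the algebraic closure of $\Q$ in the function field of $D_j$. Let $d=\dim\bC$, and let $\omega$ be a non-zero left invariant $d$-form on $\bC$ over $\Q$. Define integers $m_j\geq1$ and $a_j$ by
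\[
\operatorname{div}(\det)=\sum_jm_jD_j,\qquad\operatorname{div}(\omega)=\sum_j(a_j-1)D_j.
\]
The constants of Theorem \ref{main} are
\[
\alpha=\max_j\frac{1-a_j}{m_j},\qquad b=\Bigl|\Bigl\{j:\frac{1-a_j}{m_j}=\alpha\Bigr\}\Bigr|.
\]
They are constructed from $\fL$ alone. We write $s_j=m_js+a_j$, so that $\re s_j\geq1$ for all $j$ when $\re s\geq\alpha$.

\begin{lemma}\label{local}
Each $I_p(s,f)$ and each $A_f(s)$ converges absolutely when $\re s_j>0$ for all $j$.
\end{lemma}

\begin{proof}
Let $p$ be any prime. A bounded set of matrices in $\bC(\Q_p)$ is relatively compact in $Y(\Q_p)$, by properness. Each point of $Y(\Q_p)$ has a neighbourhood with coordinates in which $|\det|_p^s\,|\omega|_p$ is a constant multiple of $\prod_j|t_j|_p^{s_j-1}\,dt$, where the $t_j$ are equations for the divisors through the point. So $|\det|_p^s$ is integrable on bounded sets. This deals with $I_p(s,f)$.

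For $A_f(s)$, take the representatives $hz_i$ used in Lemma \ref{expansion}. For fixed $i$ the sets $hU_S$ are disjoint, have equal measure, and lie in the bounded set $M_Sz_i^{-1}$. So the sum is dominated by finitely many products of integrals of the kind just considered.
\end{proof}

For almost all $p$ the whole configuration has good reduction, and properness identifies $M_p\cap\bC(\Q_p)$ with the set of points of $Y(\Z_p)$ at which $\det\neq0$. A point of $D_j(\F_p)$ then lies over a prime $\mathfrak{p}$ of $F_j$ of norm $p$. Given a dense open subset $D_j'$ of $D_j$ which misses the other divisors, we say that $g\in Y(\Z_p)$ has \emph{type} $(j,\mathfrak{p})$ if it reduces to a point of $D_j'(\F_p)$ over $\mathfrak{p}$, and a local equation of $D_j$ has valuation $1$ at $g$.

These points give the leading terms of $I_p(s,f)$, and the next lemma evaluates $\theta_f$ on them. The norm map in its proof is the one used to define the reciprocity law of a Shimura variety \cite{Deligne}.

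\begin{lemma}\label{boundary}
The sets $D_j'$ can be chosen so that, for each $f\in\mathcal{B}$ and each $j$, one of the following holds.
\begin{enumerate}
\item For almost all $p$, we have $\theta_f(g)=O(p^{-\eta})$ whenever $g$ has type $(j,\mathfrak{p})$.
\item There is a ray class character $\chi_{f,j}$ of $F_j$ such that, for almost all $p$, we have $\theta_f(g)=\chi_{f,j}(\mathfrak{p})$ whenever $g$ has type $(j,\mathfrak{p})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\mathcal{B}$ is finite, we may shrink $D_j'$ separately for each $f$. Let $f\in V_J$, and consider the morphism
\[
\pi:\bC\to\bH_J^{\mathrm{ad}}=\prod_{i\in J}\bS_i^{\mathrm{ad}},
\]
whose target is affine. Suppose that $\pi$ does not extend over the generic point of $D_j$. Then some coordinate of some factor $\bS_i^{\mathrm{ad}}$ has a pole along $D_j$. After shrinking $D_j'$, this coordinate has negative valuation at all points of type $(j,\mathfrak{p})$, for almost all $p$. Lemma \ref{gap} gives the first alternative.

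Now suppose that $\pi$ does extend. After shrinking $D'_j$, we may assume that $\pi(g)$ is integral for $g$ of type $(j,\mathfrak{p})$. By Hilbert's Theorem 90 the map $\bC\to\bC/\bN$ lifts to a rational map from $\bC$ to $\bH$, defined over $\Q$. Let $\varphi$ be its composite with $\bH\to\bH_J$. Shrinking $D_j'$ again, we may assume that $\varphi$ is defined at our points $g$. Since $\pi(g)$ is integral, the cocharacter in the Cartan decomposition of $\varphi(g)$ is central. Thus
\[
\varphi(g)\in\nu(p)\bH_J(\Z_p)
\]
for a cocharacter $\nu$ of $\bT_J$ over $\Q_p$. For almost all $p$ the function $f$ is fixed by $\bH_J(\Z_p)$, and so
\begin{equation}\label{central}
\theta_f(g)=\psi_f(\nu(p)).
\end{equation}

It remains to identify $\nu$. Embed $F_j$ in $\overline{\Q}$, and let $D$ be the corresponding geometric component of $D_j$. The characters of $\bH_J$ over $\overline{\Q}$ form a subgroup of finite index in those of $\bT_J$. So there is a unique rational multiple $\mu$ of a cocharacter of $\bT_J$ such that
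\[
\langle\kappa,\mu\rangle=\operatorname{ord}_D(\kappa\circ\varphi)
\]
for all characters $\kappa$ of $\bH_J$. By uniqueness, $\mu$ is fixed by $\operatorname{Gal}(\overline{\Q}/F_j)$. Remove from $D_j'$ the points which lie on any component of a divisor $\operatorname{div}(\kappa\circ\varphi)$ not contained in $D_j$. There are only finitely many such components, since the character group is finitely generated.

For almost all $p$, the prime $\mathfrak{p}$ gives an embedding $\iota:F_j\to\Q_p$, which we extend to algebraic closures. Near the reduction of $g$, the function $\kappa\circ\varphi$ is a unit times the $\langle\kappa,\mu\rangle$-th power of a local equation of $D$. So $\kappa(\varphi(g))$ has valuation $\langle\kappa,\mu\rangle$ for every $\kappa$, and therefore $\nu=\iota(\mu)$. Points of type $(j,\mathfrak{p})$ exist for infinitely many $\mathfrak{p}$, by the Lang--Weil estimate and Hensel's lemma. It follows that $\mu$ is itself a cocharacter, defined over $F_j$.

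Let $n_\mu$ be the composite homomorphism
\[
\operatorname{Res}_{F_j/\Q}\mathbb{G}_m\xrightarrow{\ \mu\ }\operatorname{Res}_{F_j/\Q}(\bT_J)_{F_j}\xrightarrow{\ \mathrm{norm}\ }\bT_J,
\]
and put $\chi_{f,j}=\psi_f\circ n_\mu$. This is a continuous character of finite order of the finite ideles of $F_j$. By (\ref{positive}) it is trivial on the totally positive elements of $F_j^\times$, so it is a ray class character. The idele which is $p$ at $\mathfrak{p}$ and $1$ elsewhere is sent by $n_\mu$ to $\iota(\mu)(p)=\nu(p)$. So (\ref{central}) gives the second alternative.
\end{proof}

\section{Counting the subgroups isomorphic to $G_0$}

Let $\mathcal{D}(f)$ be the set of $j$ for which the second alternative of Lemma \ref{boundary} holds.

\begin{lemma}\label{euler}
There is $\delta>0$ such that, for each $f\in\mathcal{B}$,
\[
\prod_{p\notin S}I_p(s,f)=Q_f(s)\prod_{j\in\mathcal{D}(f)}L(s_j,\chi_{f,j}),
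\]
where $Q_f(s)$ is an Euler product which converges absolutely, and is bounded and holomorphic, on $\re s>\alpha-\delta$.
\end{lemma}

\begin{proof}
We may assume that $\eta\leq\frac12$. Put $\epsilon=\eta/2$ and $\delta=\epsilon/\max_jm_j$, so that $\re s_j>1-\epsilon$ throughout the half-plane.

Let $p$ be large. Then $dg=p^d|\bC(\F_p)|^{-1}|\omega|_p$, and $|\bC(\F_p)|=p^d+O(p^{d-1/2})$. Suppose that $x\in Y(\F_p)$ lies on $D_j$ exactly for $j$ in a set $\Sigma$. The points which reduce to $x$ form a copy of $(p\Z_p)^d$, on which
\[
|\det|_p^s\,|\omega|_p=\prod_{j\in\Sigma}|t_j|_p^{s_j-1}\,dt.
\]
The integral of $|\det|_p^s\,dg$ over the part where each $t_j$ has a given valuation $e_j\geq1$ is therefore
\begin{equation}\label{cell}
|\bC(\F_p)|^{-1}\prod_{j\in\Sigma}(p-1)p^{-e_js_j}.
\end{equation}

The points with $\Sigma$ empty make up $U_p$, and contribute $1$ to $I_p(s,f)$. For any other $\Sigma$ there are $O(p^{d-|\Sigma|})$ choices of $x$. Since $|\theta_f|\leq1$, it follows from (\ref{cell}) that the terms with $\sum e_j\geq2$ contribute $O(p^{-2+2\epsilon})$ in all. So do the terms with $x\in D_j\setminus D_j'$, as there are only $O(p^{d-2})$ such points.

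What remains are the points of type $(j,\mathfrak{p})$. By the Lang--Weil estimate, $D_j'$ has $p^{d-1}+O(p^{d-3/2})$ points over each $\mathfrak{p}$ of norm $p$. Lemma \ref{boundary} now gives
\[
I_p(s,f)=1+\sum_{j\in\mathcal{D}(f)}\ \sum_{\mathrm{N}\mathfrak{p}=p}\chi_{f,j}(\mathfrak{p})p^{-s_j}+O(p^{-1-\epsilon}),
\]
uniformly in the half-plane. Dividing by the factors above $p$ of the $L$-functions leaves $1+O(p^{-1-\epsilon})$. The finitely many remaining factors are bounded and holomorphic, by Lemma \ref{local}.
\end{proof}

The same calculation applies with $\theta_f$ replaced by $1$. Every $j$ then occurs, with the trivial character. Taking $G_0=G$ in Lemma \ref{dictionary}, we obtain
\begin{equation}\label{wedge}
\zeta_G^\wedge(s)=Q(s)\prod_{j=1}^r\zeta_{F_j}(s_j),
\end{equation}
where $Q(\alpha)$ is an absolutely convergent product of positive numbers. So $\zeta_G^\wedge$ has abscissa $\alpha$, and a pole of order $b$ there. Points of type $(1,\mathfrak{p})$ give subgroups of index $p^{m_1}$ for a set of primes of positive density, so $\alpha\geq1/m_1>0$.

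We must still rule out cancellation between the terms of Lemma \ref{expansion}. This follows from a recurrence argument.

\begin{lemma}\label{return}
Every subgroup $H$ of finite index in $G$ with $\widehat H\cong\widehat G$ contains a subgroup isomorphic to $G$.
\end{lemma}

\begin{proof}
Take $G_0=G$. Then $M$ is a monoid, and $H_{gg'}\leq H_g$ for $g,g'\in M$. Write $H=H_g$. Replacing $g$ by a power, we may assume that it lies in $M^\circ=M\cap\bC(\Af)$.

Put $\Omega=\bC(\Q)gM^\circ$, so that $\Omega g\subseteq\Omega$. Each of these two sets is left invariant under $\bC(\Q)$ and right invariant under an open subgroup. Their characteristic functions have the same mean, and so $\Omega g=\Omega$. Since $g\in\Omega$, it follows that $1\in\Omega$. Hence $gg'\in\bC(\Q)$ for some $g'\in M^\circ$, and $H_{gg'}\cong G$.
\end{proof}

The groups $H$ in Lemma \ref{return} fall into finitely many isomorphism classes. So there is an integer $m$ such that each contains a copy $H_1$ of $G$ with $|H:H_1|\leq m$. Given $H_1$, every such $H$ lies in the subgroup of $\exp\fL$ generated by the $m!$-th roots of the elements of $H_1$. This subgroup contains $H_1$ with finite index (see \cite[Chapter 6]{Segal}), and the index depends only on $m$ and on the isomorphism type of $H_1$. Thus each $H_1$ arises from at most $c$ groups $H$, for some constant $c$. For real $\sigma>\alpha$ we get
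\[
\zeta_G^\wedge(\sigma)\leq c\,m^\sigma\zeta_G^\cong(\sigma).
\]
With (\ref{wedge}), this shows that $\zeta_G^\cong(\sigma)\gg(\sigma-\alpha)^{-b}$ as $\sigma$ decreases to $\alpha$. The same is true of $G_0$, which has the same Lie algebra. Counting only the subgroups which lie in $G_0$, we conclude that
\begin{equation}\label{lower}
\zeta_{G,G_0}(\sigma)\geq|G:G_0|^{-\sigma}\zeta_{G_0}^\cong(\sigma)\gg(\sigma-\alpha)^{-b}.
\end{equation}

Lemmas \ref{expansion}, \ref{local} and \ref{euler} continue $\zeta_{G,G_0}(s)$ to $\re s>\alpha-\delta$. The $L$-function of a ray class character has at most a simple pole, at $1$, and grows polynomially in vertical strips. After decreasing $\delta$, the only possible pole of $\zeta_{G,G_0}$ is therefore at $\alpha$, and its order is at most $b$. By Landau's theorem the series converges for $\re s>\alpha$, and by (\ref{lower}) the order of the pole is exactly $b$. This is the first part of Theorem \ref{main}.

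For the second part we use the Tauberian theorem in \cite[Th\'eor\`eme A.1]{CLT2}. It applies to a Dirichlet series with non-negative coefficients and abscissa $\alpha>0$, which continues to a larger half-plane with polynomial growth and with a single pole, of order $b$ at $\alpha$. It says that the sum of the first $n$ coefficients is $n^\alpha P(\log n)+O(n^{\alpha-\delta'})$ for some $\delta'>0$, where $P$ has degree $b-1$ and positive leading coefficient. We have verified all these hypotheses, so Theorem \ref{main} is proved.

\section{Counting the subgroups of $\Gamma$}

Let $B$ be the rational quaternion algebra with $i^2=-1$, $j^2=-11$ and $ij=-ji$. It is ramified at $11$ and at infinity. We write $\nr$ for its reduced norm, and $B^0$ for its elements of trace zero. Put $v=(1+j)/2$, so that $v^2=v-3$ and $iv=\bar vi$. The lattice $\cO$ with basis $1,v,i,iv$ is a maximal order, with norm form
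\begin{equation}\label{norm}
(u_1^2+u_1u_2+3u_2^2)+(u_3^2+u_3u_4+3u_4^2).
\end{equation}
Define $\beta:B\times B\to B^0$ by $\beta(x,y)=\bar xy-\bar yx$. Then
\[
\beta(1,v)=\beta(i,iv)=j,\qquad\beta(1,i)=2i,
\]
\[
\beta(1,iv)=\beta(v,i)=2iv,\qquad\beta(v,iv)=2iv-6i.
\]
So we can identify $\Gamma/\Gamma'$ with $\cO$, the elements $y_1,y_2,y_3$ with $j,2i,2iv$, and the commutator map with $\beta$. The derived group $\Gamma'$ is also the centre of $\Gamma$.

\begin{lemma}\label{aut}
Over any field of characteristic zero, the invertible linear maps of $B$ which preserve the kernel of $\beta:\bigwedge^2B\to B^0$ are the maps $x\mapsto axc$ with $a,c$ invertible. Such a map has determinant $\nr(ac)^2$, and it induces a map of determinant $\nr(ac)^3$ on $B^0$.
\end{lemma}

\begin{proof}
A map $g$ preserves the kernel if and only if it preserves the space of alternating forms $\operatorname{tr}(\bar xye)$ with $e\in B^0$. The operators which relate the forms with $e=j$ and $e=ij$ to the non-degenerate form with $e=i$ are right multiplications, and they generate the algebra of all right multiplications. Their conjugates under $g$ are again right multiplications, so $g$ normalizes this algebra. The Skolem--Noether theorem now shows that $g(x)=axc$. The converse, and the determinant on $B^0$, follow from
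\[
\beta(axc,ayc)=\nr(ac)\,c^{-1}\beta(x,y)c.\qedhere
\]
\end{proof}

Let $H$ have finite index in $\Gamma$, and let $X$ be its image in $\cO$. Then $H'$ is spanned by $\beta(X,X)$, and the centre of $H$ is $H\cap\Gamma'$. If $\widehat H\cong\widehat\Gamma$, these two subgroups must coincide. When they do, $H$ and its completions are determined up to isomorphism by the restriction of $\beta$ to $X$. By Lemma \ref{aut}, we then have $H\cong\Gamma$ if and only if $X=a\cO c$ for some $a,c\in B^\times$. Similarly $\widehat H\cong\widehat\Gamma$ if and only if $X$ has this form locally at every prime.

Let $X\subseteq\cO$ satisfy the local condition. Then $|\cO:X|=n^2$ and $|\Gamma':H'|=n^3$ for some integer $n$. The subgroups $H$ with image $X$ and with $H\cap\Gamma'=H'$ correspond to the complements to $\Gamma'/H'$ in an abelian group with quotient $X\cong\Z^4$. There are $n^{12}$ of them, each of index $n^5$. So $X$ contributes $n^{-w}$, where $w=5s-12$.

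The non-zero two-sided ideals of $\cO$ are $m\cO$ and $mj\cO$ with $m\geq1$. They are all principal, and they are counted according to reduced norm by $\rho(w)$. The non-zero right ideals are counted by $\xi(w)$, and so are the left ideals \cite{Voight}. Call a one-sided ideal \emph{primitive} if it lies in no proper two-sided ideal.

\begin{lemma}\label{factor}
The lattices $X\subseteq\cO$ which satisfy the local condition are the products $X=\mathfrak{t}\mathfrak{r}\mathfrak{l}$ of a non-zero two-sided ideal, a primitive right ideal and a primitive left ideal. The factors are unique, and $n$ is the product of their reduced norms. Moreover $X=a\cO c$ for some $a,c\in B^\times$ if and only if $\mathfrak{r}$ and $\mathfrak{l}$ are principal.
\end{lemma}

\begin{proof}
The factorization can be checked locally. At $11$, each lattice $a\cO_pc\subseteq\cO_p$ is a two-sided ideal, and the only primitive ideal is $\cO_p$. For $p\neq11$ we have $\cO_p\cong M_2(\Z_p)$, and we can write $X_p=p^ea\cO_pc$ with $a,c\in\cO_p\setminus p\cO_p$. Then $a\cO_pc$ is not contained in $p\cO_p$, so $e$ is determined by $X_p$ and $e\geq0$. The other factors are recovered from $X_p\cO_p=p^ea\cO_p$ and $\cO_pX_p=p^e\cO_pc$.

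If $\mathfrak{r}$ and $\mathfrak{l}$ are principal, then $X$ has the stated form. Conversely, let $X=a\cO c$. The left order of $\mathfrak{r}$ equals that of $X$, which is $a\cO a^{-1}$. So $a^{-1}\mathfrak{r}$ is a two-sided fractional ideal, and is therefore principal. The same argument applies to $\mathfrak{l}$.
\end{proof}

Let $\xi_0(w)$ count the non-zero principal right ideals. By conjugation it also counts the principal left ideals. The primitive ideals on either side are counted by $\xi/\rho$, and the principal ones among them by $\xi_0/\rho$. So Lemma \ref{factor} gives
\[
\zeta_\Gamma^\wedge(s)=\xi(w)^2/\rho(w),\qquad\zeta_\Gamma^\cong(s)=\xi_0(w)^2/\rho(w).
\]
Since $\cO$ has four units, $4\xi_0(w)$ is the Dirichlet series attached to the theta series $1+4q+\cdots$ of the form (\ref{norm}). This theta series is a modular form of weight $2$ and level $11$. The space of such forms is spanned by the Eisenstein series with constant term $5/12$ and Dirichlet series $\xi(w)$, and by the normalized cusp form, whose Dirichlet series is $L(E,w)$ (see \cite{DS}). Comparing the first two coefficients, we find that
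\[
\xi_0(w)=\tfrac35\,\xi(w)+\tfrac25\,L(E,w).
\]
This establishes Theorem \ref{example}.

Finally we prove Corollary \ref{limits}. By Theorem \ref{main}, the limiting proportion is the value of $\zeta_G^\cong/\zeta_G^\wedge$ at $s=\alpha$. For $\Gamma$ the rightmost pole is at $w=2$, where $\xi$ has a pole and $L(E,w)$ does not. The value is therefore $9/25$.

For $\Gamma\times\Z$ the conditions on $X$ are unchanged. The centre of $H$ must now meet $\Gamma'$ in $H'$, and it projects onto some subgroup $m\Z$ of $\Z$. Given $X$ and $m$, there are $n^3$ choices for this centre, and then $(n^3m)^4$ choices for $H$, each of index $n^5m$. So the two series are obtained from those of Theorem \ref{example} by putting $w=5s-15$ and multiplying by $\zeta(s-4)$. The rightmost pole is now at $s=5$, where $w=10$, and the limit is $(\xi_0(10)/\xi(10))^2$, as claimed.

\end{document}
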